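\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\let\term\emph
\newcommand{\sma}{\wedge}
\newcommand{\iso}{\cong}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\sq}{/\!\!/}
\newcommand{\bF}{{\mathbb{F}}}
\newcommand{\bQ}{{\mathbb{Q}}}
\newcommand{\bZ}{{\mathbb{Z}}}
\newcommand{\fm}{{\mathfrak{m}}}
\newcommand{\fn}{{\mathfrak{n}}}
\newcommand{\aA}{{\mathscr{A}}}
\newcommand{\aC}{{\mathscr{C}}}
\newcommand{\aD}{{\mathscr{D}}}
\newcommand{\aM}{{\mathscr{M}}}
\newcommand{\aP}{{\mathscr{P}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\re}{re}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}[equation]{Theorem}
\newtheorem*{main}{Main Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
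\numberwithin{equation}{section}

\begin{document}

\title[Residue Fields for Derived Categories]
{Residue fields for derived categories in stable homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55P43; Secondary 55N22, 18G80}

\begin{abstract}
The derived category of an $E_{3}$ ring spectrum $R$ has a braided
smash product. We show that it also has residue fields: If
$K(n)_{*}R\neq 0$, then $R$ admits a map of $E_{1}$ ring spectra to a
Morava $K$-theory of height $n$. When the mod $p$ homology of $R$
vanishes, these maps detect nilpotence and determine the thick
subcategories of perfect $R$-modules. An $E_{2}$ structure is not
enough.
\end{abstract}

\maketitle

\section*{Introduction}

Much of commutative algebra is done one point at a time. Every nonzero
commutative ring maps to a field, and extension of scalars along such
maps turns questions about perfect complexes into linear algebra. The
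work of Devinatz, Hopkins, and Smith \cite{DHS,HS} gave stable homotopy
theory the same method. The residue fields of the sphere spectrum are
the Morava $K$-theories, and they decide which maps of finite spectra
are nilpotent and which finite spectra can be built from one another.

To ask for such a theory over another ring spectrum $R$, one needs a
smash product on its derived category $\aD_{R}$. Mandell
\cite{Mandell} showed that this takes very little commutativity:
$\aD_{R}$ is monoidal when $R$ is $E_{2}$, braided when $R$ is
$E_{3}$, and symmetric when $R$ is $E_{4}$. Important examples live at
these finite levels. The Brown--Peterson spectrum is $E_{4}$ and not
$E_{\infty}$ \cite{BM,Lawson,Senger}, its truncations have $E_{3}$
forms \cite{HW}, and for each $m$ and each type there are generalized
Moore spectra that are $E_{m}$ \cite{Burklund}. This raises the question of whether
the smash product alone forces $\aD_{R}$ to have points in the way that
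the derived category of a commutative ring does.

The general existence theorems known so far assume an $E_{\infty}$ structure.
Mathew \cite{Mathew} constructed residue fields for rational
$E_{\infty}$ ring spectra with Noetherian even homotopy. The chromatic
Nullstellensatz of Burklund, Schlank, and Yuan \cite[Theorem~D]{BSY}
says that every nonzero $T(n)$-local $E_{\infty}$ ring spectrum maps to
a Lubin--Tate spectrum, and so to a Morava $K$-theory. Its proof uses
the full theory of power operations and the fact that pushouts of
$E_{\infty}$ ring spectra are smash products. Neither is available for
$E_{m}$ ring spectra, and the conclusion itself fails, because $p$ can
be nilpotent in a nonzero $K(n)$-local $E_{m}$ ring spectrum. Tensor
triangular geometry provides abstract substitutes for points in great
generality \cite{BKS,Balmer,BHR}, but these need not take values in
modules over a field.

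By a \term{Morava $K$-theory} of height $n<\infty$ we mean an $E_{1}$
algebra $K$ over the Lubin--Tate spectrum of an algebraically closed
field $k$ whose homotopy ring is the quotient $k[u^{\pm1}]$, $|u|=2$.
A \term{residue field} of $R$ is a map of $E_{1}$ ring spectra
$R\to K$ to a Morava $K$-theory with the following K\"unneth
properties for perfect $R$-modules and maps between them:
\begin{gather*}
\dim K\sma_{R}(X\sma_{R}Y)=(\dim K\sma_{R}X)(\dim K\sma_{R}Y),\\
K\sma_{R}(f\sma_{R}g)=0\quad\Longleftrightarrow\quad
K\sma_{R}f=0\ \text{ or }\ K\sma_{R}g=0.
\end{gather*}
Here $\dim$ denotes the dimension of the homotopy groups over the
graded field $\pi_{*}K$. We prove the following.

\begin{main}
Let $R$ be a $p$-local $E_{3}$ ring spectrum.
\begin{enumerate}
\item For $0\leq n<\infty$, $R$ has a residue field of height $n$ if
and only if $K(n)_{*}R\neq 0$.
\item A map $f$ of perfect $R$-modules is smash nilpotent if and only
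if it vanishes at every residue field of $R$ and $H\bF_{p}\sma_{S}f$ is
smash nilpotent as a map of $H\bF_{p}\sma_{S}R$-modules.
\item Suppose $H_{*}(R;\bF_{p})=0$. A perfect $R$-module $X$ lies in
the thick subcategory generated by a perfect $R$-module $Y$ if and only
if $X$ vanishes at every residue field at which $Y$ vanishes.
\end{enumerate}
\end{main}

The theorem has no finiteness, evenness, or connectivity hypothesis. The
assumption in~(3) holds whenever $R$ is $K(n)$-local, $T(n)$-local, or
$L_{n}^{f}$-local, and it makes the last condition in~(2) empty. The
target in~(1) can be any prescribed Morava $K$-theory, after enlarging
$k$. One immediate consequence is that when $K(n)_{*}R\neq0$ for some finite $n$,
perfect $R$-modules have an integer Euler characteristic, which splits
the map $\bZ\to K_{0}(R)$.

The hypotheses cannot be dropped. At the prime $2$ we construct an
$E_{2}$ ring spectrum that has nonzero $K(n)$-homology for every
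$n\geq1$ and no ring map to any Morava $K$-theory of positive height.
(We do not give an example at odd primes.) Thus, in the hierarchy of
\cite{Mandell}, residue fields appear together with the braiding. At
infinite height they can fail to exist even for $E_{\infty}$ ring
spectra; see Section~\ref{secexample} and the work of Riedel
\cite{Riedel}. For $n\geq 1$ the structure on the map $R\to K$ also
cannot be improved, since $K$ is not an $E_{2}$ ring spectrum
\cite[4.18]{MNN}.

The proof borrows several ideas. Its plan, to split all perfect
modules over a large algebra, is that of Deligne's construction of
fiber functors \cite{Deligne}. The passage from an abelian quotient
category to a module by way of an injective hull is from Balmer,
Krause, and Stevenson \cite{BKS}. Section~\ref{secfree} adapts the two
main steps of \cite{DHS}. The new ingredient is a way of making a
homotopy class central without losing any information. It rests on a
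count of cells in a synthetic category, a technique introduced by
Burklund \cite{Burklund}.

\section{Outline and Preliminaries}\label{secoutline}

We use $\infty$-categories, with \cite{HA} as our reference. For an
$E_{3}$ ring spectrum $R$, the category $\aM_{R}$ of left $R$-modules
is $E_{2}$ monoidal. An \term{$R$-algebra} is an $E_{1}$ algebra in
$\aM_{R}$; the smash product of two $R$-algebras is an $R$-algebra. For
an $E_{2}$ algebra $A$ in a presentably $E_{2}$ monoidal category, the
left $A$-modules form a monoidal category, and the free module functor
and extension of scalars are monoidal \cite[\S4.8.5, \S5.1]{HA}. When
$R$ is understood, we write $\sma$ for $\sma_{R}$. The \term{perfect}
modules are the retracts of finite cell modules. They are dualizable,
and so a map $X\to Y$ between them has \term{mates}
$R\to X^{\vee}\sma Y$ and $X\sma Y^{\vee}\to R$.

A \term{pointed} object is an object $W$ with a map from the unit; we
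write $\bar W$ for the cofiber of that map. The free $E_{1}$ algebra on
$W$ has an exhaustive increasing filtration that starts with the unit
and has quotients $\bar W^{\sma m}$, $m\geq1$. The free $E_{2}$ algebra
on $W$ has such a filtration with quotients $D_{m}\bar W$, the colimit of a
diagram with value $\bar W^{\sma m}$ on the space of unordered
configurations of $m$ points in the plane \cite[\S3.1.3]{HA}. Given an
$E_{2}$ algebra $A$ and a map $g\colon I\to A$, we write $A\sq g$ for
the free $E_{1}$ algebra in $A$-modules on the pointed module
$A\to A/(A\sma I)$. The composite $I\to A\to A\sq g$ is null.

For $n\geq1$ and $k$ algebraically closed of characteristic $p$, let
$E=E(k)$ be the Lubin--Tate spectrum of the height $n$ Honda formal
group over $k$. It is an $E_{\infty}$ ring spectrum, functorial in $k$
and in automorphisms of the formal group \cite{GH,Ell}, with
\[
\pi_{*}E=W(k)[\![u_{1},\ldots,u_{n-1}]\!][u^{\pm1}],\qquad
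\fm=(u_{0},\ldots,u_{n-1})\subset \pi_{0}E,\qquad u_{0}=p.
\]
For $n=0$ we take $k$ of characteristic zero, $E(k)=Hk[u^{\pm1}]$, and
$\fm=0$. A Morava $K$-theory over $k$ is an $E$-algebra $K$ with
$\pi_{*}K=\pi_{*}E/\fm$; these exist by \cite{Angeltveit}. As a pointed
$E$-module, $K$ is the smash product of the cofibers $E/u_{i}$. Every
$K$-module is a wedge of suspensions of $K(n)$, and an $E$-module $A$
has $K\sma_{E}A=0$ if and only if $K(n)_{*}A=0$. For $k\subset k'$ we
write $K_{k'}=E(k')\sma_{E(k)}K$.

\begin{defn}
Let $F$ be an $R$-algebra. A map $f$ of $R$-modules is \term{$F$-null},
\term{$F$-injective}, or \term{$F$-surjective} when the map $F\sma f$
of left $F$-modules is null, has a retraction, or has a section,
respectively.
\end{defn}

For consecutive maps $f,g$ in a cofiber sequence, $f$ is $F$-null
exactly when $g$ is $F$-injective, and $g$ is $F$-null exactly when $f$
is $F$-surjective. A map $I\to R$ is $F$-null exactly when its composite
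with $R\to F$ is null. Because of the braiding, the $F$-null maps are
closed under smashing on either side with any module. In particular, a
map of perfect modules is $F$-null if and only if its dual or either of
its mates is. A left $F$-module $N$ is a retract of $F\sma N$, and so
$N\sma f$ is null for every $F$-null map $f$.

We deduce the Main Theorem from the following more precise statement.

\begin{thm}\label{thmpoint}
Let $R$ be an $E_{3}$ ring spectrum, $F_{0}$ an $R$-algebra with
$K(n)_{*}F_{0}\neq0$, and $K$ a Morava $K$-theory of height $n$ over
$k_{0}$. Then there exist an algebraically closed field
$k\supset k_{0}$ and a residue field $R\to K_{k}$ at which every
$F_{0}$-null map of perfect modules vanishes.
\end{thm}

The idea is to enlarge $F_{0}$ to an algebra $F$ for which every map
$I\to R$ from a perfect module is either $F$-null or $F$-surjective.
Induction on the cells of $I$ leads to the problem of killing a class
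$x\in\pi_{*}F$ without killing $F$. The methods of \cite{DHS} would
apply if $F$ were an $E_{2}$ ring spectrum, but it cannot be one when
$n\geq 1$. We instead show that the classes $x$ that arise can be made central.

\begin{defn}
Let $W$ be a pointed perfect $R$-module. An \term{$F$-complement} in $W$
is a map $g\colon I\to W$ of perfect modules such that $I\to\bar W$ is
$F$-surjective and the map from $R$ to the cofiber of $g$ is
$F$-injective.
\end{defn}

\begin{thm}\label{thmcentral}
Let $g\colon I\to W$ be an $F$-complement, let $A$ be the free $E_{2}$
algebra in $\aM_{R}$ on the pointed module $W$, and let $Q=A\sq g$. For
every left $F$-module $N$, the map $N\to N\sma Q$ is injective on
homotopy groups. In particular, if $F\neq0$ then $F\sma A\neq0$.
\end{thm}

Once a class is central, the following form of the nilpotence theorem
lets us kill it. Let $d$ be $1$ or $2$, let $B$ be the free $E_{2}$
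ring spectrum on a class $z$ of degree $d$, and regard the sphere $S$ as a
$B$-module by sending $z$ to zero.

\begin{thm}\label{thmfree}
Let $U$ be an $E_{1}$ algebra in $B$-modules that receives a map of
ring spectra from a Morava $K$-theory. Suppose $U\sma_{B}S=0$. If
$d=1$, then $U=0$. If $d=2$, then $z$ is invertible in $\pi_{*}U$.
\end{thm}

These two theorems lead to an $R$-module with one-dimensional
homotopy. To give it a commuting action of $K$, we also need the
following extension of the Hopkins--Mahowald theorem.

\begin{thm}\label{thmparam}
Let $n\geq1$ and let $A$ be an $E_{2}$ algebra over $E$ with
$K(n)_{*}A\neq0$. Then the kernel of $\pi_{0}E\to\pi_{0}A$ is contained
in $\fm^{2}$.
\end{thm}

\subsection*{Outline}
We prove Theorems~\ref{thmfree}, \ref{thmcentral}, and~\ref{thmparam}
in Sections~\ref{secfree}, \ref{seccentral}, and~\ref{secparam}.
Section~\ref{secclosed} constructs the algebra $F$ and studies an
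associated abelian category. Section~\ref{secmain} proves
Theorem~\ref{thmpoint} and the Main Theorem. Section~\ref{secexample},
which is independent of the others, contains the counterexamples.

\section{The Free $E_{2}$ Ring Spectrum on a Sphere}\label{secfree}

This section proves Theorem~\ref{thmfree}. Everything is localized at
$p$, and $n$ is the height of the Morava $K$-theory in the statement.

The ring spectrum $B=\Sigma^{\infty}_{+}\Omega^{2}S^{d+2}$ is graded by
weight, with $z$ in weight $1$. We work with graded $B$-modules that
vanish in negative weights. A class or cell of weight $w$ and degree $m$
has \term{defect} $(d+1)w-m$. We write $M[\ell]$ for $M$ with weights
raised by $\ell$ and degrees raised by $(d+1)\ell$. This shift preserves
defects, and $\Sigma^{-1}$ raises them by one. Since
\[
S\sma_{B}S\simeq\Sigma^{\infty}_{+}\Omega S^{d+2}\simeq\bigvee_{w\geq0}S[w],
\]
the $B$-module $S$ has a cell structure with one cell $B[w]$ for each
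$w\geq0$. Let $G_{\ell}$ be the subcomplex of cells of weight less than
$\ell$, so that $G_{1}=B$ and $G_{2}=B/z$. The map $G_{\ell}\to S$ is
universal among maps from modules built from cells of weight less than
$\ell$. From now on, $\ell$ denotes a number of the form $dp^{j}$.

\begin{lem}\label{lemcofiber}
The module $G_{p\ell}$ has a finite filtration with quotients
$G_{\ell}[i\ell]$, $0\leq i<p$. Moreover, there are cofiber sequences
\[
\Sigma^{-2}G_{\ell}[p\ell]\xrightarrow{\ b\ }G_{\ell}\to H,\qquad
\Sigma^{-1}G_{p\ell}[\ell]\to H\to G_{p\ell}.
\]
\end{lem}

\begin{proof}
Let $\gamma\colon S\to S[\ell]$ be the map of $B$-modules adjoint to the
projection $S\sma_{B}S\to S[\ell]$. The homology of $\Omega S^{d+2}$ is
the tensor algebra on a primitive class $\sigma$ of degree $d+1$. On the
cell of weight $w$, the degree of $\gamma$ is the coefficient of
$\sigma^{w-\ell}\otimes\sigma^{\ell}$ in the coproduct of $\sigma^{w}$.
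The class $\sigma^{d}$ is even and primitive, so this coefficient is
$\binom{\lfloor w/d\rfloor}{p^{j}}$. It is a $p$-local unit for
$\ell\leq w<p\ell$. For $0<i<a\leq p$, the map $\gamma^{i}$ therefore
restricts to give a cofiber sequence
\[
G_{i\ell}\to G_{a\ell}\to G_{(a-i)\ell}[i\ell].
\]
The cases $a=i+1$ give the filtration. Let $H$ be the fiber of the
composite
\[
G_{p\ell}\xrightarrow{\ \gamma\ }G_{(p-1)\ell}[\ell]\to G_{p\ell}[\ell].
\]
The first map has fiber $G_{\ell}$ and the second has fiber
$\Sigma^{-1}G_{\ell}[p\ell]$, which gives the first cofiber sequence.
The second is the definition of $H$.
\end{proof}

\begin{lem}\label{lemline}
In weight $w$, the homotopy of $G_{\ell}$ vanish in defect
greater than $w/\ell$.
\end{lem}

\begin{proof}
We use induction on $w$ and, for fixed $w$, downward induction on $j$.
For $\ell>w$ the claim holds because $G_{\ell}$ agrees with $S$ in weight
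$w$. In general, Lemma~\ref{lemcofiber} builds $G_{\ell}$ by extensions from
$G_{p\ell}$, $\Sigma^{-1}G_{p\ell}[\ell]$, and
$\Sigma^{-2}G_{\ell}[p\ell]$. By induction, when these are nonzero in
weight $w$, their defects are at most
\[
\frac{w}{p\ell},\qquad 1+\frac{w-\ell}{p\ell},\qquad
2+\frac{w-p\ell}{\ell},
\]
and each of these is at most $w/\ell$.
\end{proof}

\begin{lem}\label{lemtel}
The telescope $G_{\ell}[b^{-1}]$ is $K(n)$-acyclic.
\end{lem}

\begin{proof}
The rational homology of $G_{d}$ lies in finitely many weights. By
Lemma~\ref{lemcofiber} the same is true of $G_{\ell}$, and this settles
the case $n=0$. For $n\geq1$, let $k(n)$ be the connective cover of
$K(n)$ and consider the following property of a graded module $M$.
\begin{quote}
There is a constant $C$ such that $v_{n}^{C}$ annihilates every element
of $k(n)_{*}M$ of weight $w$ and defect greater than $C\log(w+2)$.
\end{quote}
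The property is preserved by shifts and extensions, so it holds for
$G_{\ell}$ if it holds for $G_{d}$. It implies the lemma because $b$
raises weight by $p\ell$ and defect by $2$, so that under iteration of
$b$ the defect of a class grows linearly with its weight.

For $d=1$, the mod $p$ homology of $G_{d}$ is $H_{*}\Omega^{2}S^{3}$. For
$d=2$ it is $H_{*}\Omega^{2}S^{4}/(z)$, which the splitting
$\Omega^{2}S^{4}\simeq\Omega S^{3}\times\Omega^{2}S^{7}$ identifies with
$H_{*}\Omega^{2}S^{7}$. In both cases, by \cite[III]{CLM}, it has a
basis of monomials in classes $x_{i}$ ($i\geq0$), with exponents at most
one, and classes $y_{i}$ ($i\geq1$). Here $x_{i}$ and $y_{i}$ have weight
$dp^{i}$ and defects $1$ and $2$, respectively; at $p=2$,
$y_{i}=x_{i-1}^{2}$. The Milnor primitive $Q_{n}$ acts as the derivation
with $Q_{n}x_{i}=\pm y_{i-n}^{p^{n}}$ for $i>n$ that is zero on the other
generators \cite{Yamaguchi}. The $Q_{n}$-homology therefore has as a
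basis the monomials in $x_{0},\ldots,x_{n}$ and the $y_{i}$ in which each
$y_{i}$ has exponent less than $p^{n}$. In weight $w\geq1$ these have
defect at most $n+1+2p^{n}\log_{p}w$.

In each weight, $k(n)_{*}G_{d}$ is a finite sum of cyclic
$\bF_{p}[v_{n}]$-modules. The generator of any summand not annihilated
by $v_{n}$ gives a nonzero class in the $Q_{n}$-homology. Since
multiplication by $v_{n}$ lowers defect, such a summand lies entirely
within the bound above. Thus $v_{n}$ annihilates all classes of larger
defect.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmfree}]
Since $S$ is the colimit of the $G_{\ell}$, the unit of $U$ maps to zero
in $U\sma_{B}G_{\ell}$ for some $\ell$. Let $\iota\colon N\to B$ be the
fiber of $B\to G_{\ell}$. Then the map of left $U$-modules
$U\sma_{B}\iota$ has a section. It follows that the map
\[
N\sma_{B}N\sma_{B}N\sma_{B}G_{p\ell}\to G_{p\ell}
\]
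given by three applications of $\iota$ has a section after applying
$U\sma_{B}(-)$. The cells of $N$ have defect $1$ and weight less than
$\ell$. The cells of the source of the displayed map therefore have
defect $3$ and weight less than $(3+p)\ell\leq3p\ell$. By
Lemma~\ref{lemline} this map is null, and so $U\sma_{B}G_{p\ell}=0$.

Now suppose $U\sma_{B}G_{p\ell}=0$ for any given $\ell$. By
Lemma~\ref{lemcofiber}, $b$ is an equivalence on $U\sma_{B}G_{\ell}$,
and so this spectrum is equivalent to $U\sma_{B}G_{\ell}[b^{-1}]$. It is
$K(n)$-acyclic by Lemma~\ref{lemtel} and the bar construction, and it is
a $U$-module, so it is zero. By downward induction $U\sma_{B}G_{d}=0$,
which is the assertion.
\end{proof}

\section{Making a Class Central}\label{seccentral}

In this section we prove Theorem~\ref{thmcentral} and combine it with
Theorem~\ref{thmfree}. The proof takes place in a category of synthetic
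modules, as in \cite{HL,Pstragowski}, of which we need only the simplest
version.

Let $\aC$ be the category of perfect $R$-modules, and let $\aP$ be the
category of functors from $\aC^{\op}$ to spectra that preserve finite
products. Day convolution makes $\aP$ presentably $E_{2}$ monoidal
\cite[\S4.8.1]{HA}. The functor
\[
\nu\colon\aM_{R}\to\aP,\qquad \nu M=\tau_{\geq0}\map_{R}(-,M),
\]
is $E_{2}$ monoidal and preserves filtered colimits. It is not exact,
but it preserves split cofiber sequences. The inclusion of $\aC$ extends
to a colimit-preserving $E_{2}$ monoidal functor
$\re\colon\aP\to\aM_{R}$ with $\re\nu\simeq\id$, whose right adjoint
sends $M$ to $\map_{R}(-,M)$.

Say that $Y$ in $\aP$ is \term{low} when the cofiber of
$Y(c)\to\map_{R}(c,\re Y)$ has no homotopy in degrees $\geq0$, for all $c$
in $\aC$. The low objects are closed under extensions and filtered
colimits, and $\Sigma^{j}\nu M$ is low for $j\leq0$.

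Say that $Y$ has \term{type $j$} when there is a perfect module $c$ such
that
\[
\nu N\sma Y\simeq\Sigma^{j}\nu(N\sma c)
\]
for every left $F$-module $N$. Since $N\sma c$ is again a left
$F$-module, types add under smash products.

\begin{proof}[Proof of Theorem~\ref{thmcentral}]
Let $X$ be the cofiber of $g$, pointed by $R\to W\to X$, and let $Z$ be
the fiber of $\nu X\to\nu\Sigma I$. Then $Z$ is pointed,
$\re Z\simeq W$ as pointed modules, and the connecting map
\[
\tilde g\colon\Sigma^{-1}\nu\Sigma I\to Z
\]
realizes to $g$, up to sign.

We claim that $\bar Z$ has type $-1$. It is the fiber of
$\nu X/\nu R\to\nu\Sigma I$. Since $R\to X$ is $F$-injective,
$\nu N\sma(\nu X/\nu R)\simeq\nu(N\sma\bar X)$. Since $I\to\bar W$ is
$F$-surjective, the cofiber sequence $\bar X\to\Sigma I\to\Sigma\bar W$
splits after smashing with $N$. Therefore
\[
\nu N\sma\bar Z\simeq\Sigma^{-1}\nu(N\sma\Sigma\bar W),
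\]
as claimed.

Let $\tilde A$ be the free $E_{2}$ algebra in $\aP$ on the pointed object
$Z$, and let $\tilde Q=\tilde A\sq\tilde g$. Then $\re\tilde A\simeq A$
and $\re\tilde Q\simeq Q$. The space of unordered configurations of $m$
points in the plane has the homotopy type of a CW complex of dimension
$m-1$. Hence $D_{m}\bar Z$ is built by extensions from objects
$\Sigma^{i}\bar Z^{\sma m}$ with $0\leq i\leq m-1$, which have type
$i-m<0$. The algebra $\tilde Q$ has a filtration starting with $\tilde A$
whose quotients are $\tilde A\sma(\nu\Sigma I)^{\sma m}$, and
$\nu\Sigma I$ has type $0$. Thus $\tilde Q/\nu R$ is built by extensions
and sequential colimits from objects of type at most $0$. It follows
that the third term in the cofiber sequence
\[
\nu N\to\nu N\sma\tilde Q\to Y
\]
is low.

This sequence realizes to $N\to N\sma Q\to\re Y$. Evaluate it at
$c=\Sigma^{i}R$. Since $Y$ is low, every element of $\pi_{i}\re Y$ lifts
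to $\pi_{0}Y(c)$, and the boundary of such a lift lies in
$\pi_{-1}(\nu N)(c)=0$. The boundary map $\pi_{i}\re Y\to\pi_{i-1}N$ is
therefore zero for all $i$. The last assertion follows because
$F\to F\sma Q$ factors through $F\sma A$.
\end{proof}

Now suppose given maps of perfect modules
\[
\phi\colon I\to\Sigma^{d}R,\qquad \psi\colon I\to R,
\]
where $\phi$ is $F$-surjective and the restriction of $\psi$ to the
fiber of $\phi$ is $F$-null. Then $F\sma\psi$ is the composite of
$F\sma\phi$ with right multiplication by a class $x\in\pi_{d}F$. We
call $x$ the \term{ratio} of $\psi$ to $\phi$.

\begin{prop}\label{propkill}
Let $F$ be a nonzero $R$-algebra that receives a map of ring spectra
from a Morava $K$-theory. Let $x\in\pi_{d}F$ be the ratio of $\psi$ to
$\phi$. If $d=1$, or if $d=2$ and $x$ is not invertible, then
$F\sma(R\sq\psi)\neq0$.
\end{prop}

\begin{proof}
Let $W=R\vee\Sigma^{d}R$, pointed by the first summand, and let
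$g=(\psi,-\phi)\colon I\to W$. Under $R$, the cofiber of $g$ is
equivalent to the cofiber of the restriction of $\psi$ to the fiber of
$\phi$, and so $g$ is an $F$-complement. In the notation of
Theorem~\ref{thmcentral},
\[
A=R\sma_{S}B,\qquad Q=A\sq(\psi-z\phi).
\]
Let $U=F\sma Q$. Because $\aM_{R}$ is $E_{2}$ monoidal, $U$ is an algebra
in $A$-modules, and hence in $B$-modules. Extension of scalars along
$z\mapsto0$ gives
\[
U\sma_{B}S\simeq F\sma(R\sq\psi).
\]
By Theorem~\ref{thmcentral}, $U\neq0$. For $d=1$, Theorem~\ref{thmfree}
finishes the proof.

For $d=2$, it remains to see that $z$ is not invertible in $U$. The map
$I\to U$ given by $\psi$ equals both $x\phi$ and $z\phi$. Since $\phi$ is
$U$-surjective, $x=z$ in $\pi_{*}U$. The cofiber $N$ of right
multiplication by $x$ on $F$ is a nonzero left $F$-module. By
Theorem~\ref{thmcentral} again, $N\sma Q\neq0$, and this is the cofiber
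of right multiplication by $x$ on $U$.
\end{proof}

\section{The Lubin--Tate Parameters}\label{secparam}

This section proves Theorem~\ref{thmparam}. Let $\fn$ be the set of
elements of $\pi_{0}E$ that map to zero in some $E_{2}$ $E$-algebra $A$
with $K\sma_{E}A\neq0$. We must show that $\fn\subset\fm^{2}$. We use four
properties of $\fn$.

First, $\fn$ is a proper ideal. If $K\sma_{E}A$ and $K\sma_{E}A'$ are
nonzero, then so is $K\sma_{E}A\sma_{E}A'$, because $K\sma_{E}A$ is a free
$K$-module; and $A\sma_{E}A'$ is an $E_{2}$ $E$-algebra.

Second, $\fn$ contains $\fm^{2}$. For $a,b\in\fm$, consider the cofiber
sequence
\[
E/b\xrightarrow{\ g\ }E/ab\to E/a.
\]
Since $a$ and $b$ are $K$-null, $g$ is a $K$-complement in the pointed
module $E/ab$. By Theorem~\ref{thmcentral}, the free $E_{2}$ algebra on
$E/ab$ shows that $ab\in\fn$.

Third, $\fn$ is invariant under the automorphisms of the Honda formal
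group $\Gamma$, since we can restrict $E$-algebra structures along the
corresponding automorphisms of $E$.

Fourth, $p\notin\fn$. By the Hopkins--Mahowald theorem, an $E_{2}$ ring
spectrum in which $p=0$ is an $H\bF_{p}$-module \cite[4.18]{MNN}, and so
is $K(n)$-acyclic.

Choose the $u_{i}$ to be the Araki parameters \cite[A2.2]{Ravenel}, so
that the universal deformation of $\Gamma$ has
\[
[p](x)\equiv\sum_{i<n}u_{i}x^{p^{i}}\pmod{\fm^{2},\,x^{p^{n}}}.
\]
For $0<r<n$, the power series $x+_{\Gamma}x^{p^{r}}$ is an automorphism of
$\Gamma$ that is congruent to $x+x^{p^{r}}$ modulo $x^{p^{n}}$. This
automorphism (or its inverse, depending on conventions) induces a
$W(k)$-linear automorphism $\alpha$ of $\pi_{0}E$ for which there is a lift
$s(x)$ of $x+_{\Gamma}x^{p^{r}}$ satisfying
$s(\alpha_{*}[p](x))=[p](s(x))$. Modulo $(\fm^{2},x^{p^{n}})$, this
equation reads
\[
\sum_{i<n}\alpha(u_{i})x^{p^{i}}\equiv
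\sum_{i<n}u_{i}\bigl(x^{p^{i}}+x^{p^{i+r}}\bigr).
\]
Thus, modulo $\fm^{2}$, $\alpha$ fixes $u_{i}$ for $i<r$ and sends $u_{r}$
to $u_{r}+p$.

Now suppose that $\fn$ is not contained in $\fm^{2}$. Then it contains an
element $v=\lambda_{0}u_{0}+\cdots+\lambda_{r}u_{r}$ with
$\lambda_{i}\in W(k)$ and $\lambda_{r}$ a unit. If $r=0$, then $p\in\fn$.
If $r>0$, then $\alpha(v)-v\equiv\lambda_{r}p$ modulo $\fm^{2}$, and again
$p\in\fn$. This contradiction completes the proof of
Theorem~\ref{thmparam}.

\section{Closed Algebras}\label{secclosed}

We now take up the situation of Theorem~\ref{thmpoint}. For
$k\supset k_{0}$ algebraically closed, write $R_{k}=E(k)\sma_{S}R$. We
consider pairs $(k,F)$, where $F$ is a nonzero $R_{k}$-algebra with a map
of $E(k)$-algebras $K_{k}\to F$. One such pair is
$(k_{0},K\sma_{S}F_{0})$. An \term{extension} of $(k,F)$ is a pair
$(k',F')$ with $k\subset k'$, together with a map of $R_{k'}$-algebras
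$E(k')\sma_{E(k)}F\to F'$ under $K_{k'}$. The source of this map has
homotopy $k'\otimes_{k}\pi_{*}F$, and so is itself an extension.

\begin{defn}
A pair $(k,F)$ is \term{closed} when the following holds for all maps
$\psi,\psi'\colon I\to R_{k}$ with $I$ perfect. If $\psi-\lambda\psi'$ is
$F'$-null for some extension $(k',F')$ and some $\lambda\in\pi_{0}E(k')$,
then $\psi-\lambda\psi'$ is $F$-null for some $\lambda\in\pi_{0}E(k)$.
\end{defn}

\begin{lem}\label{lemclosed}
Every pair has a closed extension.
\end{lem}

\begin{proof}
A chain of extensions has an upper bound: Take the union of the fields,
extend scalars, and take the colimit of the algebras. This is a filtered
colimit of nonzero ring spectra, and so is nonzero. Given $(k,F)$,
well-order the equivalence classes of diagrams $(\psi,\psi')$ over $k$.
Treat them in turn, passing at each step to an extension in which some
$\psi-\lambda\psi'$ is null if there is such an extension. Repeat this
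whole procedure $\omega_{1}$ times, obtaining fields $k_{\beta}$ with
union $k'$. An element of $\pi_{0}E(k')$ has only countably many
coordinates, so $E(k')$ is the colimit of the $E(k_{\beta})$. Every
diagram $(\psi,\psi')$ over $k'$ is then defined over some $k_{\beta}$, and
has been treated.
\end{proof}

Fix a closed extension $(k,F)$ of $(k_{0},K\sma_{S}F_{0})$. From here until the end
of Section~\ref{seckunneth}, we write $R$, $E$, and $K$ for $R_{k}$,
$E(k)$, and $K_{k}$.

\begin{prop}\label{propscalar}
Let $x\in\pi_{d}F$ be the ratio of $\psi$ to $\phi$, for any integer $d$.
Then $x$ is in the image of $\pi_{d}E$. In particular, $x$ is zero or
invertible, and it is zero if $d$ is odd.
\end{prop}

\begin{proof}
Multiplying by a power of $u$, we can assume that $d$ is $1$ or $2$. For
$d=1$, Proposition~\ref{propkill} gives an extension in which $\psi$ is
null. Since $(k,F)$ is closed, $\psi$ is $F$-null, and $x=0$.

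For $d=2$ we use an argument of Amitsur \cite{Amitsur}. Choose an
algebraically closed field $k'\supset k$ of cardinality greater than
$\dim_{k}\pi_{0}F$, and put $y=u^{-1}x$. If $y-\lambda$ were invertible in
$k'\otimes_{k}\pi_{0}F$ for every $\lambda\in k'$, the inverses would be
linearly dependent. Then $y$ would satisfy a nonzero polynomial over
$k'$, which is impossible because the linear factors of that polynomial
are invertible. So $x-\lambda u$ is not invertible for some $\lambda$,
which we lift to $\pi_{0}E(k')$. This class is the ratio of
$\psi-\lambda u\phi$ to $\phi$ over $k'$. By Proposition~\ref{propkill},
$\psi-\lambda u\phi$ is null in some extension. Since $(k,F)$ is closed,
$\psi-\lambda'u\phi$ is $F$-null for some $\lambda'\in\pi_{0}E$, and then
$x=\lambda'u$.
\end{proof}

\begin{prop}\label{propdich}
For $I$ perfect, every map $f\colon I\to R$ is $F$-null or $F$-surjective.
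Dually, every map $R\to I$ is $F$-null or $F$-injective.
\end{prop}

\begin{proof}
We can assume that $I$ is a finite cell module, and we argue by induction on the
number of cells, the case $I=0$ being trivial. Choose a cofiber sequence
\[
\Sigma^{d-1}R\xrightarrow{\ a\ }I'\to I\xrightarrow{\ \phi\ }\Sigma^{d}R
\]
in which $I'$ has fewer cells. If $f|_{I'}$ is $F$-surjective, then so is
$f$; by induction we can therefore assume that $f|_{I'}$ is $F$-null. By
induction applied to the dual of $I'$, the map $a$ is $F$-injective or
$F$-null. In the first case $I'\to I$ is $F$-surjective, and $f$ is
$F$-null. In the second case $\phi$ is $F$-surjective, and the ratio of
$f$ to $\phi$ is zero or invertible by Proposition~\ref{propscalar}.
\end{proof}

We restate these results in terms of an abelian category. The
finitely presented contravariant additive functors on the homotopy category of
$\aC$ form an abelian category, in which every object is the image of a
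map of representable functors. Every homological functor on $\aC$
extends to an exact functor on this category \cite[Ch.~5]{Neeman}. We
apply this to the functor that sends $c$ to $[-,F\sma c]$ on perfect
$F$-modules, and we let $\aA$ be the Serre quotient by the kernel. We
obtain a homological functor
\[
h\colon\aC\to\aA
\]
such that $h(f)$ is zero, a monomorphism, or an epimorphism exactly when
$f$ is $F$-null, $F$-injective, or $F$-surjective. Every subobject of
$h(c)$ is the image of $h(g)$ for some map $g\colon I\to c$ in $\aC$.

\begin{prop}\label{propsimple}
The objects $h(\Sigma^{d}R)$ are simple, and every object of $\aA$ has a
finite composition series with these as factors. Moreover,
\[
\Hom_{\aA}(h(\Sigma^{d}R),h(R))=\pi_{d}E/\fm.
\]
\end{prop}

\begin{proof}
Simplicity is Proposition~\ref{propdich}. Induction on cells gives
composition series for the objects $h(c)$, and every object is a
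subquotient of one of these. The graph of a morphism
$h(\Sigma^{d}R)\to h(R)$ is the image of some map
$(\phi,\psi)\colon I\to\Sigma^{d}R\vee R$. Then $\phi$ is $F$-surjective and
$\psi$ is $F$-null on its fiber. By Proposition~\ref{propscalar}, the
morphism is induced by an element of $\pi_{d}E$. Such an element is
$F$-null exactly when it lies in $\fm\pi_{d}E$.
\end{proof}

\begin{prop}\label{propsocle}
Every morphism $s\colon h(\Sigma^{d}R)\to h(R\sma_{E}K)$ is induced by a
unique element of $\pi_{d}K$.
\end{prop}

\begin{proof}
The $E$-module $K=\bigwedge_{i}E/u_{i}$ has one cell of dimension $|T|$ for each subset
$T$ of $\{0,\ldots,n-1\}$. Let $K^{r}$ be the subcomplex of cells with
$|T|\leq r$. Since the $u_{i}$ are $F$-null, the objects
$h(R\sma_{E}K^{r})$ form an increasing filtration of $h(R\sma_{E}K)$ whose
quotients are the sums $\bigoplus_{|T|=r}h(\Sigma^{r}R)$. By
Proposition~\ref{propsimple}, it suffices to show that $s$ lands in
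filtration zero.

Suppose that $s$ has filtration exactly $r\geq1$, with a nonzero
component at $T$, and choose $i\in T$. Smash together the Bocksteins
$E/u_{j}\to\Sigma E\to\Sigma E/u_{j}$ for $j\in T\setminus\{i\}$ and the
identity maps of the other factors. The resulting map
$K\to\Sigma^{r-1}K$ lowers filtration by $r-1$ and carries the cell $T$
to the cell $\{i\}$. Composing with it, we can assume that $r=1$. By
Proposition~\ref{propsimple}, $d$ is then odd, and we can take $d=1$. The
components of $s$ in $\bigoplus_{i}h(\Sigma R)$ are scalars
$\lambda_{i}\in k$, not all zero. Lift them to $W(k)$ and put
$v=\sum\lambda_{i}u_{i}$, an element of $\fm$ that is not in $\fm^{2}$. The
extension
\[
0\to h(R)\to h(R/v)\to h(\Sigma R)\to0
\]
is the pullback along $(\lambda_{i})$ of the extension
$h(R\sma_{E}K^{1})$, and so $s$ splits it.

The image of the splitting is the image of $h(g)$ for some
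$g\colon I\to R/v$, and this $g$ is an $F$-complement. By
Theorem~\ref{thmcentral}, the free $E_{2}$ algebra $A$ on the pointed
module $R/v$ has $F\sma A\neq0$. As $F\sma A$ is a $K$-module, the bar
construction shows that $K(n)_{*}A\neq0$. But $A$ is an $E_{2}$ algebra
over $E$ in which $v=0$, contradicting Theorem~\ref{thmparam}.
\end{proof}

\section{Proof of the Main Theorem}\label{secmain}

We construct the map $R\to K$ in~\ref{secmap} and check its properties
in~\ref{seckunneth}. This proves Theorem~\ref{thmpoint}. Taking $F_{0}=R$
gives part~(1) of the Main Theorem, the other implication there being
clear. Parts~(2) and~(3) are proved in~\ref{secnil} and~\ref{secthick}.

\subsection{The Map to Morava $K$-Theory}\label{secmap}

Let $\Lambda=R\sma_{E}K^{\op}$, so that a $\Lambda$-module is an $R$-module
with a commuting right action of $K$. Let $\aC_{K}$ be the category of
perfect $\Lambda$-modules. Since $K$ is a perfect $E$-module, the free
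and forgetful functors restrict to an adjunction
\[
L\colon\aC\rightleftarrows\aC_{K}\colon V,\qquad Lc=c\sma_{E}K.
\]
Define $h_{K}\colon\aC_{K}\to\aA_{K}$ as we defined $h$, but using the
homological functor $hV$. Both $L$ and $V$ preserve $F$-null maps. They
therefore induce an adjoint pair of exact functors between $\aA$ and
$\aA_{K}$, and $V$ is faithful. By Proposition~\ref{propsocle},
\begin{equation}\label{eqend}
\Hom_{\aA_{K}}(h_{K}(\Sigma^{d}\Lambda),h_{K}(\Lambda))=\pi_{d}K.
\end{equation}

The object $h_{K}(\Lambda)$ is simple. To see this, let $Y$ be a nonzero
subobject. Then $VY$ is nonzero, and so receives a nonzero map from some
$h(\Sigma^{d}R)$ by Proposition~\ref{propsimple}. The adjoint
$h_{K}(\Sigma^{d}\Lambda)\to Y\subset h_{K}(\Lambda)$ is nonzero, and hence an
isomorphism by~\eqref{eqend}. The same holds for the suspensions of
$\Lambda$.

Let $J$ be the injective hull of $h_{K}(\Lambda)$ in the Grothendieck
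category $\Ind\aA_{K}$. Extending by filtered colimits, we regard $h_{K}$
as a homological functor from all $\Lambda$-modules to $\Ind\aA_{K}$ that
preserves sums. By Brown representability, there is a $\Lambda$-module
$M$ with
\[
[N,M]_{\Lambda}\iso\Hom(h_{K}(N),J).
\]
Every map from a simple object to $J$ lands in $h_{K}(\Lambda)$. By
\eqref{eqend}, $\pi_{*}M$ is therefore free of rank one over $\pi_{*}K$, and
so $M\simeq K$ as a right $K$-module. The action of $R$ on $M$ is then a
map of $E_{1}$ ring spectra
\[
R\to\End_{K^{\op}}(M)\simeq K.
\]

\subsection{The K\"unneth Properties}\label{seckunneth}

For a perfect $R$-module $c$, the graded dual of $\pi_{*}(K\sma_{R}c)$ is
\[
[\Sigma^{*}c,M]_{R}\iso\Hom(Lh(\Sigma^{*}c),J).
\]
The functor $\Hom(L(-),J)$ on $\aA$ is exact. It takes the value $k$ on
$h(R)$ and the value $0$ on $h(\Sigma R)$, and these are the only simple
objects up to isomorphism. It follows that $\dim K\sma_{R}c$ is the length of $h(c)$, and
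that $K\sma_{R}f=0$ if and only if $f$ is $F$-null.

The functor $c\sma(-)$ preserves $F$-null maps, and so induces an exact
endofunctor of $\aA$. This endofunctor takes $h(\Sigma^{d}R)$ to $h(\Sigma^{d}c)$, and
so multiplies lengths by the length of $h(c)$. This is the first
K\"unneth property.

If $f$ or $g$ is $F$-null, then so is $f\sma g$. If neither is, then their
mates with source $R$ are $F$-injective by Proposition~\ref{propdich}.
The smash product of these mates is then $F$-injective, and up to
braiding it is the mate of $f\sma g$. Since $F\neq0$, $f\sma g$ is not
$F$-null. This is the second K\"unneth property.

Finally, extension of scalars from the original ring spectrum $R$ to
$R_{k}$ is monoidal and takes $F_{0}$-null maps to $F$-null maps. The
composite $R\to R_{k}\to K_{k}$ therefore has all the properties asserted
in Theorem~\ref{thmpoint}.

\subsection{The Nilpotence Theorem}\label{secnil}

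Now let $R$ be any $p$-local $E_{3}$ ring spectrum. The second K\"unneth
property implies that a map of perfect modules vanishes at a given
residue field if and only if its mates do. It also implies that smash
nilpotent maps vanish at every residue field, which gives one direction
of~(2).

For the other direction, suppose that $f$ is not smash nilpotent. Let
$e\colon R\to X$ be its mate and let $g\colon I\to R$ be the fiber of $e$.
The colimit $T$ of the modules $X^{\sma j}$ along the maps $\id\sma e$ is
nonzero, because $R\to T$ is nonzero. Since $eg=0$, the map $T\sma g$ is
null on each $X^{\sma j}\sma I$. Hence $T\sma g\sma N$ is zero on homotopy
groups for every module $N$.

Let $M$ be the $R$-module representing the functor
$N\mapsto\Hom(\pi_{0}(T\sma N),\bQ/\bZ)$. Then $M\neq0$, and
$g\sma M\colon I\sma M\to M$ is null by the previous paragraph. The
endomorphism algebra $F_{0}$ of $M$ in $\aM_{R}$ is thus a nonzero
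$R$-algebra for which $g$ is $F_{0}$-null. By \cite[Theorem~3]{HS},
$K(n)_{*}F_{0}\neq0$ for some $n$ with $0\leq n\leq\infty$, where
$K(\infty)=H\bF_{p}$.

If $n<\infty$, Theorem~\ref{thmpoint} gives a residue field at which $g$
vanishes. There $e$ is injective, and so $f$ does not vanish. If
$n=\infty$, then $e$ and all its smash powers become split injective over
the nonzero algebra $H\bF_{p}\sma_{S}F_{0}$, and so $H\bF_{p}\sma_{S}f$ is not
smash nilpotent. This proves~(2).

\subsection{The Thick Subcategory Theorem}\label{secthick}

Part~(3) follows from~(2) by the argument of \cite{HS}. The modules that
vanish at a given residue field form a thick subcategory, which gives
one direction. Conversely, suppose that $X$ vanishes wherever $Y$ does, and let
$g\colon I\to R$ be the fiber of the coevaluation $R\to Y^{\vee}\sma Y$. At
a residue field where $Y$ does not vanish, the coevaluation is nonzero,
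and so $g$ vanishes. At the other residue fields $X$ vanishes. Thus
$g\sma\id_{X}$ vanishes at all of them, and by~(2),
$g^{\sma j}\sma X^{\sma j}$ is null for some $j$, which we take to be a
power of $2$.

Since $R$ generates the perfect modules, every thick subcategory is
closed under smashing with perfect modules. The cofiber $C$ of $g^{\sma j}$
therefore lies in the thick subcategory generated by $Y$, and so does
the retract $X^{\sma j}$ of $C\sma X^{\sma j}$. Any perfect module $c$ is a
retract of $c\sma c^{\vee}\sma c$, and so lies in the thick subcategory
generated by $c\sma c$. Applying this repeatedly shows that $X$ lies in
the thick subcategory generated by $Y$.

\section{An $E_{2}$ Ring Spectrum without Residue Fields}\label{secexample}

We close by showing that the Main Theorem fails when the smash product
is only monoidal. Let $p=2$. Let $A=S[\theta^{\pm1}]$ be obtained from the
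free $2$-local $E_{1}$ ring spectrum on a class $\theta$ of degree $1$ by
inverting $\theta$, so that $A\simeq\bigvee_{j\in\bZ}S^{j}$. Let $R$ be the
topological Hochschild cohomology of $A$, that is, the endomorphism ring
spectrum of $A$ as a bimodule. It is an $E_{2}$ ring spectrum
\cite{McClureSmith}, and it comes with a ring map $R\to A$.

\begin{thm}
For every $n\geq1$, $K(n)_{*}R\neq0$, but there is no map of ring spectra
from $R$ to a Morava $K$-theory of height $n$.
\end{thm}

\begin{proof}
The first assertion follows from the ring map to $A$. The bimodule $A$
is the cofiber of a map of free bimodules
$A\sma_{S}S^{1}\sma_{S}A\to A\sma_{S}A$. This has two consequences. First,
the kernels of $\pi_{*}R\to\pi_{*}A$ and $K(n)_{*}R\to K(n)_{*}A$ are square
zero ideals, since an endomorphism in the kernel is null on the bottom
cell. Second, there is a fiber sequence
\[
R\to A\to\Sigma^{-1}A
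\]
in which the second map is the commutator with $\theta$. This map sends
the summand $S^{j}$ to the summand $\Sigma^{-1}S^{j+1}$ with degree
$\pm(1-(-1)^{j})$, and so it is zero on $K(n)$-homology. Thus
$K(n)_{*}R\to K(n)_{*}A$ is surjective.

Taking $j=1$, we find a map $m\colon S/2\to R$ whose composite to $A$ is
the projection to the top cell followed by $\theta$. The restriction
$x\in\pi_{0}R$ of $m$ to the bottom cell maps to zero in $A$, so $x^{2}=0$.
The image $\tilde\theta\in K(n)_{1}R$ of the top cell lifts the unit
$\theta$ along a square zero extension, so it is a unit.

Suppose that $R\to K$ is a ring map to a Morava $K$-theory of height $n$.
Since $\pi_{0}K$ is a field, $x$ maps to zero. Since $\pi_{1}K=0$, the
composite $S/2\to R\to K$ is then null. The unit $\tilde\theta$ therefore
maps to zero in the nonzero ring $K(n)_{*}K$, a contradiction.
\end{proof}

Finally, the restriction to finite height in part~(1) of the Main Theorem
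is necessary even for $E_{\infty}$ ring spectra. The perfect modules over
the Tate spectrum $R=H\bF_{p}^{tC_{p}}$ form the stable module category of
$\bF_{p}[C_{p}]$. The regular representation is zero in that category and
is an iterated extension of $p$ copies of the unit, and so $p[R]=0$ in
$K_{0}(R)$. Hence $R$ has no $E_{1}$ map to a ring spectrum whose homotopy is a
graded field concentrated in even degrees, as such a map would define an
integer Euler characteristic.

\end{document}
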